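# ANN Data Structures for Curves and for Every Semialgebraic Metric via Shadows of Balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polygonal curves with $k$ vertices in $\mathbb R^d$ have only $kd$ degrees of freedom, yet their doubling dimension under the Fréchet distance is unbounded. We ask whether having few degrees of freedom is by itself enough for fast Approximate Nearest Neighbour (ANN) searching, and we show that it is. For every semialgebraic metric on a set of dimension $N$ we give a $(2N-1+\varepsilon)$-ANN data structure with near-linear space and polylogarithmic query time. We also give an $O(N^2)$-ANN data structure with $O(n)$ space, $O(n\log n)$ expected preprocessing time and $O(\log n)$ query time. No bound involves the spread, and the approximation factors depend on $N$ alone. The factor $2N-1$ is an exact threshold for structures built from canonical subsets, such as our first one. Below it, they need polynomial overhead, and so does data-independent hashing. The results apply to the Fréchet distance in every dimension, also under translations and rigid motions, and to Hausdorff, bottleneck and Gromov–Hausdorff distances between objects of bounded complexity.

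## 1 Introduction

Nearest neighbour searching asks us to store $n$ objects so that the one most similar to a query can be found quickly. For points in a Euclidean space of fixed dimension, approximate answers can be given with linear space and logarithmic query time. The usual explanation is the doubling property: every ball is covered by boundedly many balls of half its radius. This property alone yields the same bounds [21].

Many distances between shapes are not doubling, even when each shape is described by a few numbers. The standard example is the continuous Fréchet distance between curves of constant complexity [17]. Conradi, Driemel and Kolbe [15] get around this by moving the curves into a nearby doubling subspace. Their bounds depend polynomially on the spread of the input, and each new distance measure needs its own subspace. They ask how to reduce the dependence on the spread, and which results on doubling spaces carry over to other spaces of unbounded doubling dimension.

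We show that fast ANN searching needs no geometric assumption beyond the triangle inequality. It suffices that the objects have boundedly many real parameters and that the distance is defined by a formula in them.

### 1.1 Basic definitions

A set is *semialgebraic* if it is a finite Boolean combination of solution sets of polynomial inequalities. A function is semialgebraic if its graph is.

**Definition 1 (semialgebraic space).** A *semialgebraic space of dimension $N\ge1$* is an $N$-dimensional semialgebraic set $\mathcal M$ with a semialgebraic pseudo-metric $\operatorname{dist}:\mathcal M\times\mathcal M\to\mathbb R_{\ge0}$. The distance need not be continuous. We write $B_r(x)$ for its closed balls.

**Definition 2 (Fréchet distance).** Let $\mathbb X^{d,k}=(\mathbb R^d)^k$ be the set of polygonal curves with $k$ vertices. For two curves let
$$\mathrm d_F(X,Y)=\inf_{f,g}\max_t\|X(f(t))-Y(g(t))\|,$$
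where $f$ and $g$ range over continuous non-decreasing surjections onto the parameter intervals. The distance *under translations* or *under rigid motions* is the infimum of $\mathrm d_F(X,\phi(Y))$ over all such maps $\phi$.

**Problem definition.** Let $P\subset\mathcal M$ be a set of $n$ points and let $q\in\mathcal M$ be a query.

- In the *$c$-ANN problem* we must return $p\in P$ with $\operatorname{dist}(q,p)\le c\cdot\operatorname{dist}(q,P)$.
- In the *$(c,r)$-near neighbour problem* the radius $r>0$ is fixed in advance. We must return a point of $P\cap B_{cr}(q)$ whenever $P\cap B_r(q)\neq\emptyset$.
- A *$(c,r)$-canonical scheme* is a family of subsets of $P$. Every query selects some members whose union contains $P\cap B_r(q)$ and is contained in $B_{cr}(q)$. The *space* is the total size of the members. The *cost* of a query is the number it selects.

The space $\mathcal M$ is fixed. Constants in time and space bounds depend on it, while constants in approximation factors are absolute. We use the real RAM with roots of constant-degree polynomials, as is customary for semialgebraic range searching. Theorem 5 also uses the operations $\lfloor x\rfloor$, $\lfloor\log x\rfloor$ and $2^j$, as quadtrees do. Logarithms are binary.

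### 1.2 State of the art

For the discrete Fréchet distance, Filtser, Filtser and Katz [19] obtain $(1+\varepsilon)$-approximate near neighbours with space linear in $n$. For the continuous distance and $d=1$, structures of near-linear size are due to Driemel and Psarros [18] and Bringmann et al. [9]. Driemel and Psarros also give an $O(k)$-approximation, and they ask what is possible in the plane and beyond.

For $d\ge2$, the published structures pay either a polynomial in $n$ or a numerical parameter of the input. Afshani and Driemel [2] answer exact queries in the plane with near-linear space in time roughly $\sqrt n$. Cheng and Huang obtain factors $1+\varepsilon$ and $3+\varepsilon$ with space $n^{\Omega(k)}$ [11], and exact answers with space $n^{\operatorname{poly}(d,k)}$ [12]. The $(1+\varepsilon)$-ANN structure of [15] uses space $O(2^{O(d)}k\Phi/\varepsilon)^k\,n$, where $\Phi$ is the spread.

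Frameworks for general distance functions were given by Har-Peled and Kumar [22] and Abdelkader et al. [1]. They achieve the factor $1+\varepsilon$ under growth, fatness or convexity conditions on the balls. Without such conditions, the general tool is semialgebraic range searching. At a fixed radius it offers linear space with query time about $n^{1-1/N}$ [5], or logarithmic query time with space about $n^N$ [3]. It does not use the triangle inequality.

Walsberg [27] studies the topology of semialgebraic metric spaces. For persistence diagrams, Mitra and Virk [24] construct covers of bounded multiplicity, and Sheehy and Sheth [25] construct nearby doubling spaces.

### 1.3 Our contribution

Throughout, let $\nu=\lfloor N/2\rfloor$.

**Theorem 3.** *Let $\mathcal M$ be a semialgebraic space of dimension $N$ and fix $\varepsilon\in(0,1)$. Every set of $n$ points in $\mathcal M$ has a $(2N-1+\varepsilon)$-ANN data structure with space $O(\varepsilon^{-1}n\log^{\nu+2}n)$ and query time $O(\log^{\nu+2}n)$. For every $r>0$ it also has a $(2N-1,r)$-canonical scheme with space $O(n\log^{\nu+1}n)$ and cost $O(\log^{\nu+1}n)$.*

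The number and the degrees of the defining polynomials do not affect the approximation factor. The next theorem shows that this factor is sharp. Hashing schemes, which include locality-sensitive hashing, are defined in Section 4.

**Theorem 4.** *For every $N\ge2$ there is a semialgebraic space of dimension $N$ with the following property. Let $1\le c<2N-1$ and $\gamma=1/(2N^3)$. For infinitely many $n$, $(c,1)$-canonical schemes need space $\Omega(n^{1+\gamma})$ or cost $\Omega(n^\gamma)$ in the worst case. The same holds for $(c,1)$-hashing schemes.*

With a quadratic factor, we match the bounds of Har-Peled and Mendel [21] for doubling spaces in all three resources.

**Theorem 5.** *Every set of $n$ points in a semialgebraic space of dimension $N$ has an $O(N^2)$-ANN data structure with space $O(n)$, expected preprocessing time $O(n\log n)$ and worst-case query time $O(\log n)$. Its answers are always correct.*

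**Corollary 6.** *Fix $d$ and $k$. Any $n$ curves in $\mathbb X^{d,k}$ have a $(2kd-1+\varepsilon)$-ANN data structure with near-linear space and polylogarithmic query time. They also have an $O(k^2d^2)$-ANN data structure with space $O(n)$ and query time $O(\log n)$. This holds for the Fréchet distance, and for the Fréchet distance under translations or rigid motions.*

We know of no published structure for $d\ge 2$ that combines near-linear space, polylogarithmic query time and a constant factor without depending on the spread or a similar parameter. Section 6 allows the input curves to have any number of vertices.

Our factors are larger than $1+\varepsilon$, as Theorem 4 forces at this level of generality in the two models it covers. The constants in the running times come from quantifier elimination, and we do not optimize them.

### 1.4 Technical overview

A query $q$ and a nearby input point $p$ try to name the same point of $\mathcal M$, one coordinate at a time. The first coordinate of $q$ lies in the projection of $B_r(p)$ onto the first axis, which is a union of few intervals. An interval tree lets both parties name one value in this projection. So $B_r(p)$ has a point with that first coordinate, and by the triangle inequality this point lies in $B_{2r}(q)$. The parties now exchange roles and continue inside a hyperplane. After $N$ steps they have a common point within distance $(N-1)r$ of one and $Nr$ of the other.

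Section 2 introduces these projections, and Section 3.1 carries out the argument. Each step loses a logarithmic factor because the length of the relevant interval is unknown. Sections 3.2 and 3.3 remove this loss by using an algebraic relation between the lengths at different radii. Section 4 proves the lower bound. Section 5 passes from one radius to nearest neighbours, and Section 6 treats inputs from outside $\mathcal M$.

## 2 Semialgebraic spaces

We use the following standard facts [8]. Sets defined by first-order formulas over the ordered field $\mathbb R$ are semialgebraic. Semialgebraic maps do not increase dimension. A semialgebraic subset of $\mathbb R^m$ of dimension less than $m$ lies in the zero set of a non-zero polynomial.

**Lemma 7.** *With any of the three distances in Definition 2, $\mathbb X^{d,k}$ is a semialgebraic space of dimension $kd$.*

*Proof.* Parametrize the curves over $[1,k]$ with vertices at the integers. By [6], $\mathrm d_F(X,Y)\le r$ holds exactly when the set $\{(s,t):\|X(s)-Y(t)\|\le r\}$ contains a monotone path from $(1,1)$ to $(k,k)$. Moreover, this set is convex inside each unit square. Hence the path exists exactly when there is a monotone sequence of $2k$ points of the set from $(1,1)$ to $(k,k)$ in which consecutive points share a square. This is a first-order condition. Taking the infimum over a semialgebraic group of isometries is first-order as well, and it preserves the pseudo-metric axioms. ∎

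Many other distances are first-order by definition. Examples are the Hausdorff distance between unions of $k$ simplices, the bottleneck distance between persistence diagrams with $k$ points, the earth mover's distance between probability measures with $k$ atoms, and the Gromov–Hausdorff distance between $k$-point metric spaces.

From now on we assume $\mathcal M\subset(0,1)^N$. To arrange this, split $\mathcal M$ into the finitely many cells of a cylindrical decomposition. Each cell is mapped injectively into $\mathbb R^N$ by a coordinate projection. Then map these copies of $\mathbb R^N$ semialgebraically and bijectively onto disjoint open boxes in $(0,1)^N$, and transport the distance.

**Definition 8 (shadow).** Fix $r>0$. Let $1\le i\le N$, let $a\in\mathbb R^{i-1}$, and let $t\ge0$ be an integer. The *shadow* of $x\in\mathcal M$ over the prefix $a$ is
$$A_t(x,a)=\{z_i\;:\;z\in B_{tr}(x),\ (z_1,\dots,z_{i-1})=a\}.$$

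**Observation 9.**

1. *A shadow has $O(1)$ connected components, and they can be computed in $O(1)$ time. Each is an interval, possibly a single point.*
2. *If $\operatorname{dist}(x,y)\le r$, then $A_t(x,a)\subset A_{t+1}(y,a)$. This includes the case $x=y$.*
3. *Let $v\in A_t(x,a)$. If $i<N$, then $A_t(x,(a,v))\ne\emptyset$. If $i=N$, then $(a,v)\in B_{tr}(x)$.*

*Proof.* The condition $v\in A_t(x,a)$ is equivalent to a fixed quantifier-free formula in $(x,tr,a,v)$. Substituting the parameters leaves $O(1)$ univariate polynomials of constant degree, whose roots and signs determine the shadow. Item 2 is the triangle inequality, and item 3 follows from the definition. ∎

The *anchor* of a non-empty shadow is the midpoint of its leftmost component. It belongs to the shadow.

## 3 Finding a common point of two metric balls

In this section the radius $r$ is given.

### 3.1 Alternating search

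Consider a balanced binary search tree on a finite set $V\subset\mathbb R$, and an interval $J$ that meets $V$. Descend from the root towards $J$, and let $\operatorname{top}(J)$ be the first value met that lies in $J$. Every earlier value lies on one side of the whole interval. This gives the property underlying interval trees.

**Observation 10.** *The value $\operatorname{top}(J)$ lies on the search path of every $u\in J$.*

**Lemma 11.** *The $(2N-1,r)$-near neighbour problem can be solved deterministically with space $O(n\log^\nu n)$, preprocessing time $O(n\log^{\nu+1}n)$ and query time $O(\log^{\nu+1}n)$. There is also a $(2N-1,r)$-canonical scheme with the bounds of Theorem 3.*

*Proof.* A structure of level $i$ is given by a set $P'\subset P$ and a prefix $a\in\mathbb R^{i-1}$. We start at level 1 with $P$ and the empty prefix. At level $i$, let $u(x)$ be the anchor of $A_{i-1}(x,a)$, and call the components of $A_i(x,a)$ the *intervals of $x$*. The query *leads* at odd levels and the input leads at even levels. A leading point whose anchor is undefined is dropped from the structure.

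For $i<N$ we build a search tree as follows.

- If the query leads, $V$ consists of the midpoints of the intervals of all $p\in P'$. We assign $p$ to $\operatorname{top}(J)$ for each of its intervals $J$. The query visits every node on the search path of $u(q)$.
- If the input leads, $V=\{u(p):p\in P'\}$. We assign $p$ to every node on the search path of $u(p)$. The query visits $\operatorname{top}(J)$ for each of its intervals $J$ that meets $V$.

A node $v$ holds a structure of level $i+1$ for the points assigned to it, with prefix $(a,v)$. The query continues in the structures of all nodes it visits.

At level $N$, a point $p$ *matches* $q$ if the anchor of the leading one lies in an interval of the other. Finding a match is a one-dimensional problem. After sorting, it takes linear space and $O(1)$ binary searches. With a segment tree or a range tree, which cost another logarithmic factor in space, the set of all matches is a union of $O(\log n)$ stored subsets.

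*Every match is close.* Let $\{x,y\}=\{p,q\}$, where $x$ leads at level $N$. The point $(a,u(x))$ lies in $B_{(N-1)r}(x)\cap B_{Nr}(y)$. Hence $\operatorname{dist}(p,q)\le(2N-1)r$.

*Every close point matches.* Let $\operatorname{dist}(p,q)\le r$. We claim that at every level, $q$ visits a structure that contains $p$ and in which the leader among $p,q$ has an anchor. This holds at level 1, since $q\in B_0(q)$.

Suppose it holds at level $i$, with leader $x$ and other point $y$. By Observation 9(2), $u(x)$ lies in an interval $J$ of $y$. If $i=N$, this is a match. Otherwise $v=\operatorname{top}(J)$ exists, and by Observation 10, $p$ is assigned to $v$ and $q$ visits $v$. Since $v\in A_i(y,a)$, the shadow $A_i(y,(a,v))$ is non-empty. So $y$, which leads at level $i+1$, has an anchor there.

*Bounds.* A level at which the query leads multiplies the number of stored points by $O(1)$ and the number of visited structures by $O(\log n)$. At the other levels the two factors are exchanged. There are at most $\nu$ levels of each kind below level $N$. Each visit takes $O(\log n)$ time, and construction takes $O(\log n)$ time per stored point. ∎

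The same proof gives several trade-offs. The last one says that each additive loss of 2 in the factor removes one dimension from the range searching problem.

**Corollary 12.** *The $(4N-3,r)$-near neighbour problem can be solved with space $O(n)$ and query time $O(\log^Nn)$, or with space $O(n\log^{N-1}n)$ and query time $O(\log n)$. For $0\le j<N$ and $\varepsilon>0$, the $(2j+1,r)$-near neighbour problem can be solved with near-linear space and query time $O(n^{1-1/(N-j)+\varepsilon})$.*

*Proof.* For the first two claims, let the same party $x$ lead at all levels. At level $i$, take anchors from $A_{2i-2}$ and intervals from $A_{2i-1}$. The induction goes through because $v\in A_{2i-1}(y,a)\subset A_{2i}(x,a)$.

For the last claim, alternate so that the input leads at level $j+1$. There, replace each $p$ by a point of $B_{jr}(p)$ with prefix $a$, found by taking anchors repeatedly. Search these points with the range $B_{(j+1)r}(q)$. This is semialgebraic range searching in $\mathbb R^{N-j}$, which takes linear space and the stated time [5]. ∎

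### 3.2 A property of semialgebraic functions

**Lemma 13.** *Let $1=g_0\le g_1\le\dots\le g_{D+1}$ be semialgebraic functions on a semialgebraic set $\Omega$ of dimension at most $D$. There is a constant $\Gamma$ such that at every point of $\Omega$, some $\mu\in\{1,\dots,D+1\}$ satisfies*
$$\log g_\mu\le\Gamma\,(1+\log g_{\mu-1}).$$

*Proof.* The image of $(g_1,\dots,g_{D+1})$ has dimension at most $D$, so a non-zero polynomial $F$ vanishes on it. Evaluate $F$ at a point of the image. All its terms are non-zero and they sum to zero. Hence the two terms of largest absolute value differ by at most a constant factor.

Dividing these two terms and taking logarithms gives $\left|\sum_\mu b_\mu\log g_\mu\right|\le\Gamma_0$. Here $\Gamma_0$ depends only on $F$, and the $b_\mu$ are integers, not all zero, with $|b_\mu|\le\deg F$. For the largest $\mu$ with $b_\mu\ne0$ we obtain $\log g_\mu\le\Gamma_0+D\cdot\deg F\cdot\log g_{\mu-1}$. ∎

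### 3.3 Rounding with a constant number of candidates

**Theorem 14.** *Let $C=8N^2+6N$. For $r>0$ and $x\in\mathcal M$ one can compute in $O(1)$ time a point $h_r(x)$ and a set $H_r(x)\subset B_{Cr}(x)$ of $O(1)$ points such that*
$$\operatorname{dist}(x,y)\le r\quad\Longrightarrow\quad h_r(x)\in H_r(y).$$
*The constants do not depend on $r$. In particular, $h_r(x)\in H_r(x)$.*

In other terminology, $h_r$ is a sparse partition [23] or a consistent hash function [16]. We construct it one coordinate at a time. The two parties first agree on the exponent of a grid width and then on a grid point. This passage to logarithms is reminiscent of deterministic coin tossing [14].

**Lemma 15.** *Fix $i\le N$ and an integer $t\ge0$, and let $t^+=t+8N+6$. For $r>0$ and $a\in\mathbb R^{i-1}$ one can compute in $O(1)$ time*

- *a value $z(x,a)\in A_{t^+}(x,a)$, for any $x$ with $A_t(x,a)\ne\emptyset$, and*
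- *a set $Z(y,a)\subset A_{t^+}(y,a)$ of size $O(1)$, for any $y$,*

*such that $z(x,a)\in Z(y,a)$ whenever $z(x,a)$ is defined and $\operatorname{dist}(x,y)\le r$.*

*Proof.* Let $u$ be the anchor of $A_t(x,a)$. Let $J_j$ be the component of $A_{t+j}(x,a)$ that contains $u$, and let $|J_j|$ be its length. These intervals grow with $j$. If $|J_2|=0$, set $z(x,a)=u$.

*Choosing an exponent.* Suppose $|J_2|>0$ and put $\omega=4N+4$. For $0\le j\le4N+2$ define
$$I_j=\bigl\{e\in\mathbb Z:\ \lfloor\log|J_{\omega-j}|\rfloor\le e\le\lfloor\log|J_{\omega+j}|\rfloor\bigr\},$$
and let $\#I_j\ge1$ be its cardinality.

For $0\le\mu\le2N+1$, the ratios $g_\mu=|J_{\omega+2\mu}|/|J_{\omega-2\mu}|$ are semialgebraic functions of $(x,r,a)$, which ranges over a set of dimension at most $2N$. They satisfy $\log g_\mu\le\#I_{2\mu}\le\log g_\mu+2$. Apply Lemma 13 with $D=2N$ and put $\Lambda=2\Gamma+2$. We obtain an even $j\le4N$ with
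$$\#I_{j+2}\le\Lambda\cdot\#I_j.\tag{1}$$
Take the least such $j$. Let $2^b$ be the largest power of two not exceeding $\#I_j$, and let $e$ be the least multiple of $2^b$ in $I_j$. Then
$$|J_2|<2^{e+1}\qquad\text{and}\qquad|J_{\omega+j}|\ge2^e.\tag{2}$$

*Choosing the value.* Put $w=2^{e-2}$. By (2), $J_{\omega+j}$ contains $[u-w,u]$ or $[u,u+w]$. Let $z(x,a)$ be the least multiple of $w$ in $J_{\omega+j}\cap[u-w,u+w]$.

*The list.* For each component $J_1'$ of $A_{t+1}(y,a)$, proceed as follows. Let $J'_j$ be the component of $A_{t+j}(y,a)$ that contains $J_1'$, and define $I'_j$ from these intervals as above. If $J_1'$ is a single point, list it. If $|J_3'|>0$, then for every even $j\le4N$ do the following.

1. Let $b'$ be the least non-negative integer with $2^{b'}\ge\#I'_{j+1}/(2\Lambda)$.
2. For each multiple $e'$ of $2^{b'}$ in $I'_{j+1}$ with $|J'_1|<2^{e'+1}$, list the multiples of $2^{e'-2}$ within distance $2^{e'-2}$ of $J'_1$.

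There are at most $2\Lambda+1$ choices of $e'$, and each contributes at most 11 values. Let $Z(y,a)$ consist of the listed values that lie in $A_{t^+}(y,a)$.

*Correctness.* Let $\operatorname{dist}(x,y)\le r$ and consider the component $J_1'$ that contains $u$. Observation 9(2) gives $J_{l-1}\subset J'_l\subset J_{l+1}$ for all $l\ge1$. If $|J_2|=0$, then $J_1'=\{u\}$ and we are done.

Otherwise $|J_3'|>0$. For the index $j$ chosen by $x$, the inclusions give $I_j\subset I'_{j+1}\subset I_{j+2}$. By (1),
$$2^b>\#I_j/2\ge\#I'_{j+1}/(2\Lambda).$$
So $b\ge b'$, and $e$ is a multiple of $2^{b'}$ in $I'_{j+1}$. By (2) we also have $|J'_1|\le|J_2|<2^{e+1}$. Hence $z(x,a)$ is listed. It is kept because it lies in $J'_{\omega+j+1}$ and $\omega+j+1\le8N+6$. ∎

*Proof of Theorem 14.* For coordinate $i$, use Lemma 15 with $t=(8N+6)(i-1)$. Define $h_r(x)=(z_1,\dots,z_N)$ by $z_i=z(x,(z_1,\dots,z_{i-1}))$. The first shadow needed is non-empty since $x\in B_0(x)$, and the later ones are non-empty by Observation 9(3).

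Let $H_r(y)$ consist of all $(z_1,\dots,z_N)$ with $z_i\in Z(y,(z_1,\dots,z_{i-1}))$ for every $i$. This set has constant size, and the condition for $i=N$ places it in $B_{Cr}(y)$. By Lemma 15 it contains $h_r(x)$ whenever $\operatorname{dist}(x,y)\le r$. ∎

Storing each input point $p$ under the key $h_r(p)$ in a balanced search tree already solves the $(2C,r)$-near neighbour problem. It uses linear space and supports queries, insertions and deletions in $O(\log n)$ time.

## 4 Lower bounds for the approximation factor

We first define the second model in Theorem 4. It is a version of the list-of-points model of Andoni et al. [7].

A *$(c,r)$-hashing scheme* is a random family of pairs $(U_j,V_j)$ of subsets of $\mathcal M$. Its distribution may depend on $n$ but not on $P$. It stores the lists $P\cap U_j$, and its space is their expected total length. A query $q$ inspects the lists with $q\in V_j$. Its cost is the expected number of these lists plus the expected number of their entries outside $B_{cr}(q)$. If $P$ meets $B_r(q)$, then with probability at least $2/3$ an inspected list must meet $B_{cr}(q)$.

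The hard space is the real version of Wenger's graphs [28].

**Definition 16.** Let $v(\tau)=(1,\tau,\dots,\tau^{N-1})$. The space $\mathcal W_N$ consists of the points of $\mathbb R^N$ and the lines $y+\mathbb R\,v(\tau)$ with $\tau\in\mathbb R$ and $y_1=0$. Its metric is the shortest-path distance in the point–line incidence graph.

Any $N$ distinct vectors $v(\tau)$ form a basis, so the graph has diameter at most $2N+2$. Each relation $\operatorname{dist}\le j$ is first-order. Hence $\mathcal W_N$ is a semialgebraic space of dimension $N$. The next lemma mirrors the known diameter bound over finite fields [26].

**Lemma 17.** *Let the point $p$ lie on the line $\ell$, and let $p'\ne p$ differ from $p$ only in the last coordinate. Then $\operatorname{dist}(\ell,p')\ge2N-1$.*

*Proof.* A path of length $2j-1$ from $\ell$ to $p'$ uses $j$ lines, including $\ell$. It expresses $p'-p$ as a combination of at most $j$ distinct vectors $v(\tau)$. If $j\le N-1$, these vectors remain independent after their last coordinate is deleted. Then all coefficients vanish, which contradicts $p'\ne p$. ∎

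Write $[m]=\{1,\dots,m\}$. For an integer $R\ge2^N$ let $L=R^{N^2+N}$, and define the grid
$$G=[L]\times\prod_{i=2}^N[2LR^{i-1}].$$
Let $\mathcal L$ be the set of lines with $\tau\in[R]$ and $y_i\in[LR^{i-1}]$ for $2\le i\le N$. Each contains exactly $L$ points of $G$. So the number of incidences is
$$E=L\,|\mathcal L|=R\,|G|/2^{N-1}.$$
A *column* is a maximal subset of $G$ on which the first $N-1$ coordinates are constant. There are $2^{N-2}L^{N-1}R^{\binom{N-1}2}$ columns, and $|G|=2^{N-1}L^NR^{\binom N2}\le R^{2N^3}$.

**Lemma 18.** *Let $V\subset\mathcal L$, and let $U\subset G$ have at most $R$ points in each column. Then the number of incidences between $U$ and $V$ is at most $N|U|+(L/R)|V|$.*

*Proof.* Suppose there are more. Repeatedly delete a point that lies on at most $N$ remaining lines, or a line that contains at most $L/R$ remaining points. The assumed inequality is preserved, so the process stops with non-empty sets.

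Start at a remaining point and take $N$ steps. In each step, fix a remaining line through the current point whose parameter $\tau$ has not been used yet, and move to any remaining point on it. Staying in place is allowed. This gives at least $(L/R)^N$ walks, and at least $L^N/R^{2N}$ of them share their sequence of parameters. These walks have distinct endpoints, because their $N$ directions form a basis. Therefore
$$L^N/R^{2N}\le|U|\le R\cdot2^{N-2}L^{N-1}R^{\binom{N-1}2}.$$
This gives $L<R^{2N+2+\binom{N-1}2}$. For $N\ge2$ that exponent is at most $N^2+N$, a contradiction. ∎

*Proof of Theorem 4.* Consider pairs $(U_j,V_j)$ as in Lemma 18 with $\sum_j|U_j|\le K|G|$ and $\sum_j|V_j|\le K|\mathcal L|$. The number of incidences they cover is at most
$$NK|G|+(L/R)K|\mathcal L|=E\cdot K(2^{N-1}N+1)/R.$$
So covering $E/2$ incidences requires $K=\Omega(R)$. By linearity, this remains true if all three quantities are expectations. Both inputs below have $n\le|G|$ points, so $R\ge n^\gamma$. It therefore suffices to extract such pairs from a scheme with space $Kn$ and cost $K$.

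For a canonical scheme take $P=G$. For each member $U_j$, let $V_j$ be the set of lines in $\mathcal L$ that select it. Remove from $U_j$ the points that lie on no line of $V_j$. By Lemma 17, at most one point per column remains. All $E$ incidences are still covered.

For a hashing scheme let $n$ be the size of a column, and assume $K\le R/6$, since otherwise we are done. Restrict each $U_j$ to $G$ and each $V_j$ to $\mathcal L$. Summing the space bound over all columns as inputs gives $\sum_j|U_j|\le K|G|$ in expectation. Summing the cost bound over all lines gives $\sum_j|V_j|\le K|\mathcal L|$ in expectation. Now remove from each $U_j$ every column in which it has more than $R$ points.

Take an incidence $(p,\ell)$, and run the original scheme with the column of $p$ as input and $\ell$ as query. By Lemma 17, $p$ is the only input point in $B_c(\ell)$. So $p$ is inspected with probability at least $2/3$. By Markov's inequality, a list with more than $R$ entries is inspected with probability at most $K/R\le1/6$. Hence the incidence is covered after the removal with probability at least $1/2$. ∎

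Outside these models, note that a $c$-ANN structure for $\mathcal W_2$ with $c<3$ decides whether a non-vertical query line contains an input point. This is the online form of Hopcroft's problem.

## 5 Approximate Nearest Neighbour

Theorem 3 follows from the reduction of Har-Peled, Indyk and Motwani.

**Theorem 19 ([20]).** *Suppose that in a metric space, for every $r$, the $(c,r)$-near neighbour problem on at most $n$ points can be solved with space $\sigma(n)$ per point and query time $Q(n)$. Then, for fixed $\varepsilon\in(0,1)$, the $c(1+O(\varepsilon))$-ANN problem can be solved with space $O(\varepsilon^{-1}\sigma(n)\,n\log^2n)$ and query time $O(Q(n)\log n)$.*

*Proof of Theorem 3.* The canonical scheme is part of Lemma 11. For the ANN structure, keep one input point from each class of points at distance zero. Apply Theorem 19 to Lemma 11 and rescale $\varepsilon$. ∎

This reduction loses logarithmic factors, so Theorem 5 needs a different one. We use random sampling in the style of Clarkson [13], starting from an exact structure of polynomial size.

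**Theorem 20 ([10]).** *Given $m$ polynomials of constant degree in a constant number of variables, one can compute in time $m^{O(1)}$ a decomposition of space into cells on which all of them have constant sign. The cell containing a query point, and hence its sign vector, can be found in time $O(\log m)$.*

For $m$ points of $\mathcal M$, the signs of $O(m^2)$ polynomials in $q$ determine the order of the distances to $q$. So for some constant $\eta\ge1$ there is an exact nearest neighbour structure with space and preprocessing time $O(m^\eta)$ and query time $O(\log m)$.

Let $S\subset P$ be a non-empty sample with an $\alpha$-ANN structure, where $\alpha$ is constant. Let $\rho(x)$ be the distance from $x$ to the answer of this structure. Thus $\operatorname{dist}(x,S)\le\rho(x)\le\alpha\operatorname{dist}(x,S)$. If $\rho(x)>0$, let $r(x)$ be the power of two with
$$\frac{\rho(x)}{32C\alpha^2}<r(x)\le\frac{\rho(x)}{16C\alpha^2}.$$
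Define the *label* $\operatorname{lab}(x)=(r(x),h_{r(x)}(x))$ and the set
$$\operatorname{Lab}(x)=\bigl\{(r,z):\ r\text{ a power of two},\ r(x)/(4\alpha)\le r\le4\alpha\,r(x),\ z\in H_r(x)\bigr\}.$$
This set has constant size and contains $\operatorname{lab}(x)$. Points with $\rho(x)=0$ get no labels.

**Lemma 21.**

1. *If $\rho(x)>0$ and $\operatorname{dist}(x,y)\le r(x)$, then $\operatorname{lab}(x)\in\operatorname{Lab}(y)$.*
2. *Let $S$ consist of $m$ independent uniform draws from $P$. With probability at least $1/2$, every label belongs to $\operatorname{Lab}(p)$ for at most $b=\lceil(n/m)\ln(2n)\rceil$ points $p\in P$.*

*Proof.* For item 1, note that $r(x)\le\operatorname{dist}(x,S)/16$. So $\operatorname{dist}(x,S)$ and $\operatorname{dist}(y,S)$ are within a factor 2 of each other. Then $r(x)$ and $r(y)$ are within a factor $4\alpha$, and Theorem 14 applies.

For item 2, suppose that $(r,z)\in\operatorname{Lab}(p)\cap\operatorname{Lab}(p')$. Then
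$$\operatorname{dist}(p,p')\le2Cr\le8C\alpha\,r(p)\le\rho(p)/(2\alpha)<\operatorname{dist}(p,S).$$
We may assume $b\le n$. The sample misses the $b$ points of $P$ nearest to a given $p$ with probability at most $(1-b/n)^m\le1/(2n)$. With probability at least $1/2$ this happens for no $p$. In that case, for every $p$, fewer than $b$ points are closer to $p$ than $S$ is. ∎

We distribute $P$ into buckets indexed by labels, in one of two ways.

- *Store once:* $p$ goes into the bucket $\operatorname{lab}(p)$, and the query opens all buckets in $\operatorname{Lab}(q)$.
- *Search once:* $p$ goes into all buckets in $\operatorname{Lab}(p)$, and the query opens the bucket $\operatorname{lab}(q)$.

The non-empty buckets are kept in an array sorted lexicographically by label.

**Lemma 22.** *Let $p\in P$ and $\delta=\operatorname{dist}(p,q)$. If $p$ is in no opened bucket, then $\rho(q)\le33C\alpha^3\delta$. When storing once, we also have $\rho(p)\le32C\alpha^2\delta$.*

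*Proof.* When searching once, Lemma 21(1) shows that $\rho(q)=0$ or $\delta>r(q)$. In both cases $\rho(q)\le32C\alpha^2\delta$. When storing once, the same argument bounds $\rho(p)$, and $\rho(q)\le\alpha(\delta+\rho(p))$. ∎

**Lemma 23.** *There are a constant $\kappa$ and two $33C$-ANN data structures with the following bounds.*

1. *Space $O(n)$, expected preprocessing time $O(n\log n)$ and query time $O(\log^\kappa n)$.*
2. *Space and expected preprocessing time $O(n\log^\kappa n)$, and query time $O(\log n)$.*

*Proof.* Sets below a sufficiently large constant size are stored explicitly and scanned. Otherwise, draw a sample of $\lceil n^{1/(2\eta)}\rceil$ points and build its exact structure. This has size $O(\sqrt n)$ and gives $\alpha=1$. Form the buckets, storing once for item 1 and searching once for item 2.

Let $\theta=1-1/(4\eta)$. By Lemma 21(2), with probability at least $1/2$ all buckets have size at most $n^\theta\le n/2$. Resample until this holds, then recurse on the buckets.

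A query collects the nearest sample point, recurses into the opened buckets, and returns the best point seen. A true nearest neighbour either reaches a scanned leaf or drops out at some node. In the latter case, the sample point found at that node is a $33C$-approximation by Lemma 22.

The recursion has depth $O(\log\log n)$. A node with $n'$ points takes expected time $O(n'\log n')$ to build and time $O(\log n')$ to visit. At depth $j$ we have $\log n'\le\theta^j\log n$.

When storing once, the sets at each depth are disjoint, so preprocessing takes expected time $O(n\log n)$. A query branches $O(1)$ ways per node and visits $\log^{O(1)}n$ nodes. An inner node retains only its exact structure and one array entry per child. Sizes at least halve along every edge, so the nodes with size in $[2^j,2^{j+1})$ hold disjoint sets. The total space is therefore $\sum_jO(n2^{-j}\cdot2^{j/2})=O(n)$.

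When searching once, the total number of points grows by a constant factor per depth. Space and expected preprocessing time are thus $n\log^{O(1)}n$. A query follows a single path and takes time $\sum_jO(\theta^j\log n)=O(\log n)$. ∎

*Proof of Theorem 5.* Draw a sample $S$ of $\lceil n/\log^\kappa n\rceil$ points and build the second structure of Lemma 23 on it. This takes $O(n)$ space and gives $\alpha=33C$. Form the buckets by storing once, and resample until they all have size $O(\log^{\kappa+1}n)$. Build the first structure of Lemma 23 on each bucket.

We add one sorted table. For each $p\in P$ with $\rho(p)>0$ and each power of two $r\in[\rho(p)/(32C\alpha^2),\,2\rho(p)]$, it holds the key $(r,h_r(p))$ with a pointer to $p$. There are $O(1)$ keys per point. In total, the space is $O(n)$ and the expected preprocessing time is $O(n\log n)$.

A query first obtains the answer for $S$, and returns it if $\rho(q)=0$. Otherwise it queries the opened buckets. It also looks up $(r,z)$ for each power of two $r\in[\rho(q)/(33C\alpha^3),\,2\rho(q)]$ and each $z\in H_r(q)$, taking one point for each key found. It returns the best point seen. The time is $O(\log n)+O((\log\log n)^\kappa)=O(\log n)$.

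Let $p$ be a nearest neighbour of $q$, at distance $\delta$. There are three cases.

- If $p$ is in an opened bucket, that bucket returns a point within distance $33C\delta$.
- If $\rho(p)\le\delta$, then $\operatorname{dist}(q,S)\le2\delta$, and so $\rho(q)\le66C\delta$.
- Otherwise, Lemma 22 gives $\rho(p)/(32C\alpha^2)\le\delta<\rho(p)$ and $\rho(q)/(33C\alpha^3)\le\delta\le\rho(q)$. The power of two $r\in[\delta,2\delta)$ then lies in both ranges above. So the query finds the key $(r,h_r(p))$, and any point stored under it is within distance $2Cr\le4C\delta$ of $q$.

The approximation factor is at most $66C=O(N^2)$. ∎

Corollary 6 follows from Theorems 3 and 5 together with Lemma 7.

## 6 Generalization to arbitrary input objects

Only the queries need to come from a semialgebraic space.

**Theorem 24.** *Let a semialgebraic space $\mathcal M$ of dimension $N$ be a subspace of an arbitrary pseudo-metric space $\mathcal Z$, and let $P\subset\mathcal Z$ have $n$ points. Suppose that for each $p\in P$ we are given a point $\tilde p\in\mathcal M$ and the value $w_p=\operatorname{dist}(p,\tilde p)$, where $w_p\le\beta\operatorname{dist}(p,\mathcal M)$. Then Theorem 5 and the ANN part of Theorem 3 hold for queries in $\mathcal M$, with $N+1$ in place of $N$ and the factor multiplied by $2\beta+1$.*

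*Proof.* Equip $\mathcal M\times\mathbb R$ with the sum of the two distances. Store the points $(\tilde p,w_p)$ and query with $(q,0)$. Since $q\in\mathcal M$, we have $w_p\le\beta\operatorname{dist}(q,p)$. Hence
$$\operatorname{dist}(q,p)\le\operatorname{dist}(q,\tilde p)+w_p\le\operatorname{dist}(q,p)+2w_p\le(2\beta+1)\operatorname{dist}(q,p).\qquad∎$$

For any polygonal curve, one can compute in polynomial time a curve with $k$ vertices whose Fréchet distance to it is at most 4 times the optimum [4]. Taking $\beta=4$ gives the following.

**Corollary 25.** *Fix $d$ and $k\ge2$. Any $n$ polygonal curves in $\mathbb R^d$, of arbitrary complexity, have a data structure of size $O(n)$ that returns the index of an $O(k^2d^2)$-approximate Fréchet nearest neighbour of any query in $\mathbb X^{d,k}$ in time $O(\log n)$.*

## 7 Conclusion

In a semialgebraic metric, the number of degrees of freedom can take the place of the doubling dimension for constant-factor nearest neighbour searching. For canonical schemes with polylogarithmic overhead, the best factor valid for all spaces of dimension $N$ is exactly $2N-1$.

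Three questions remain open. First, we do not know whether the factor $O(N^2)$ in Theorem 5 can be reduced to $O(N)$. Corollary 12 achieves this at a fixed radius with either linear space or logarithmic query time. Second, Theorem 4 covers two models, and it does not exclude a better factor for other data-dependent nearest neighbour structures. Third, the lower bound concerns the spaces $\mathcal W_N$, and particular spaces may allow much better factors. It would be interesting to characterize the semialgebraic spaces in which the factor $1+\varepsilon$ is possible with polylogarithmic overhead.

## References

1. A. Abdelkader, S. Arya, G. D. da Fonseca, D. M. Mount. Approximate nearest neighbor searching with non-Euclidean and weighted distances. SODA 2019.
2. P. Afshani, A. Driemel. On the complexity of range searching among curves. SODA 2018.
3. P. K. Agarwal, B. Aronov, E. Ezra, J. Zahl. Efficient algorithm for generalized polynomial partitioning and its applications. SIAM J. Comput., 2021.
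4. P. K. Agarwal, S. Har-Peled, N. H. Mustafa, Y. Wang. Near-linear time approximation algorithms for curve simplification. Algorithmica, 2005.
5. P. K. Agarwal, J. Matoušek, M. Sharir. On range searching with semialgebraic sets II. SIAM J. Comput., 2013.
6. H. Alt, M. Godau. Computing the Fréchet distance between two polygonal curves. Int. J. Comput. Geom. Appl., 1995.
7. A. Andoni, T. Laarhoven, I. Razenshteyn, E. Waingarten. Optimal hashing-based time-space trade-offs for approximate near neighbors. SODA 2017.
8. S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry.* Springer, 2006.
9. K. Bringmann, A. Driemel, A. Nusser, I. Psarros. Tight bounds for approximate near neighbor searching for time series under the Fréchet distance. SODA 2022.
10. B. Chazelle, M. Sharir. An algorithm for generalized point location and its applications. J. Symbolic Comput., 1990.
11. S.-W. Cheng, H. Huang. Approximate nearest neighbor for polygonal curves under Fréchet distance. ICALP 2023.
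12. S.-W. Cheng, H. Huang. Solving Fréchet distance problems by algebraic geometric methods. SODA 2024.
13. K. L. Clarkson. A randomized algorithm for closest-point queries. SIAM J. Comput., 1988.
14. R. Cole, U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. Information and Control, 1986.
15. J. Conradi, A. Driemel, B. Kolbe. $(1+\varepsilon)$-ANN data structure for curves via subspaces of bounded doubling dimension. arXiv:2307.08521.
16. A. Czumaj, S. H.-C. Jiang, R. Krauthgamer, P. Veselý, M. Yang. Streaming facility location in high dimension via geometric hashing. FOCS 2022.
17. A. Driemel, A. Krivošija, C. Sohler. Clustering time series under the Fréchet distance. SODA 2016.
18. A. Driemel, I. Psarros. $(2+\epsilon)$-ANN for time series under the Fréchet distance. arXiv:2008.09406.
19. A. Filtser, O. Filtser, M. J. Katz. Approximate nearest neighbor for curves: simple, efficient, and deterministic. arXiv:1902.07562.
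20. S. Har-Peled, P. Indyk, R. Motwani. Approximate nearest neighbor: towards removing the curse of dimensionality. Theory of Computing, 2012.
21. S. Har-Peled, M. Mendel. Fast construction of nets in low-dimensional metrics and their applications. SIAM J. Comput., 2006.
22. S. Har-Peled, N. Kumar. Approximating minimization diagrams and generalized proximity search. FOCS 2013.
23. L. Jia, G. Lin, G. Noubir, R. Rajaraman, R. Sundaram. Universal approximations for TSP, Steiner tree, and set cover. STOC 2005.
24. A. Mitra, Ž. Virk. The space of persistence diagrams on $n$ points coarsely embeds into Hilbert space. arXiv:1905.09337.
25. D. R. Sheehy, S. Sheth. Nearly-doubling spaces of persistence diagrams. SoCG 2022.
26. R. Viglione. On the diameter of Wenger graphs. Acta Appl. Math., 2008.
27. E. Walsberg. On the topology of metric spaces definable in o-minimal expansions of fields. arXiv:1510.07291.
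28. R. Wenger. Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s. J. Combin. Theory Ser. B, 1991.
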